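\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\df}{\operatorname{def}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\sh}{\mathcal}

\begin{document}

\title[The Severi problem in large multiples of a K3 polarization]
{The Severi problem for K3 surfaces in large multiples of the polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a complex K3 surface with Picard group $\mathbb ZH$. For every
$\ep>0$ and all large $n$, we prove that the Severi variety of genus $g$ curves
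in $|nH|$ has exactly one primitive component whenever $g\ge\ep n^2$, and that
any other component comes from a K3 surface dominating $S$. Together with a
theorem of Karzhemanov and Konovalov, this gives irreducibility for all but
$o(n^2)$ of the possible genera.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Harris proved that plane curves of given degree and geometric genus form an
irreducible family \cite{Ha}. His proof reduces to genus zero, and this is of no
use on a K3 surface, where rational curves are rigid. With that example in mind,
Zahariuc \cite{Za} asked for a method which proceeds by induction on the degree.
He developed one for the plane and later applied it to primitive classes on
abelian surfaces \cite{Za2}.

Let $(S,H)$ be a very general polarized K3 surface, and let $V_g(nH)$ be the
variety of integral curves of geometric genus $g>0$ in $|nH|$. The Severi problem
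asks whether it is irreducible. For $n=1$, after partial results in
\cite{Km,CD}, Bruno and Lelli-Chiesa \cite{BL} proved this for $g\ge4$. Much less
is known for multiples of $H$. For fixed $S$ and large $n$, the best result we
know is Keilen's \cite{Ke}, which requires the number of nodes to be less than a
tenth of the arithmetic genus.

We solve the problem for asymptotically all genera, that is, for $g\ge\ep n^2$
and $n\gg0$ (Theorem \ref{main}). Dedieu \cite{De} observed that rational
self-maps of $S$ would produce extra components. We show that in this range
rational maps from K3 surfaces are the only possible source of them. Such maps
are excluded in \cite{KK}, a result which we use only in Corollary \ref{irr}. Our
method does not reach bounded genus, and we do not make the lower bound on $n$
explicit.

As in \cite{Ha,CH}, we force the curves of a component to contain a given curve.
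On a K3 surface, the limit may then acquire further multiple components, and we
have no usable deformation theory at such a point. Two observations replace it.
The first is a purity theorem: the codimension of a locus of reducible curves
exceeds the loss of geometric genus by at most one (Proposition \ref{purity}).
Its proof adapts the maximum principle for real-normalized differentials of
Grushevsky and Krichever \cite{GK}. The second is that two nodes which collide
on a reduced component of large genus are exchanged by monodromy, however
degenerate the rest of the curve may be (Proposition \ref{exchange}). This rests
on twisting by vertical divisors, as in the theory of limit linear series
\cite{EH}.

These two tools allow us to move genus from the multiple components to a reduced
one. We apply them to a component for which the ratio of genus to degree is
already maximal. The resulting constraint produces a reduced splitting, and the
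induction on the degree can proceed. A fuller outline opens \S\ref{proof}.

We work over $\mathbb C$.

\section{Notation and preliminaries}

\subsection{Severi varieties}
Let $S$ be a K3 surface with $\operatorname{Pic}S=\mathbb ZH$, $H$ ample, and
holomorphic $2$-form $\sigma$. The members of $|dH|$ have \emph{degree} $d$. An
integral curve $C$ has normalization $\wt C$, geometric genus $g(C)$ and
\emph{slope} $g(C)/\deg C$. For any effective divisor $C$, let $\gamma(C)$ be
the sum of the genera of its distinct components. A component is \emph{simple}
if it has multiplicity one. By stable reduction, a limit $C$ of integral curves
of genus $g$ has $\gamma(C)\le g$, and each of its multiple components has genus
at most $g-\gamma(C)+1$.

A \emph{family} $F$ is an irreducible projective variety with a finite map to
some $|dH|$. Attributes of $F$ refer to its general member, and we pass to finite
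covers when convenient. Contraction with $\sigma$ turns a tangent vector at a
general point into a holomorphic form on the normalization of each component,
and this map is injective \cite{DS}. Hence the \emph{defect}
\[ \df F=\gamma(F)-\dim F \]
is nonnegative. We call $F$ \emph{full} if $\df F=0$. The components of
$V_g(dH)$ have dimension $g$ \cite[Proposition 4.5]{DS}, so their closures, the
\emph{Severi components}, are exactly the full families of integral curves. The
components of the curves in a full family vary independently in Severi
components. A Severi component of gonality at least $4$ has nodal general member
\cite[Theorem B and its proof]{DS}.

\begin{defn}
A Severi component is \emph{primitive} if there is no finite cover $T\to S$ of
degree greater than one, with $T$ normal and irreducible, to which the
normalizations of its general members lift.
\end{defn}

\begin{thm}[Main Theorem]\label{main}
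For every $\ep>0$ there is an integer $N=N(\ep,H^2)$ with the following
property. If $n\ge N$ and $\ep n^2\le g\le 1+n^2H^2/2$, then $V_g(nH)$ has
exactly one primitive component. Any other component is the image of a primitive
Severi component of a K3 surface $T$ under a dominant rational map
$T\dashrightarrow S$ of degree greater than one.
\end{thm}

By \cite[Theorem 1.1]{KK}, a K3 surface which receives a dominant rational map,
other than an isomorphism, from a surface with trivial canonical class has Picard
number greater than one. This gives the following.

\begin{cor}\label{irr}
In the range of Theorem \ref{main}, the variety $V_g(nH)$ is irreducible.
\end{cor}

\subsection{Big curves}
From now on $\ep$ is fixed and $n$ is large. The symbols $O(1)$ and $O(n)$ hide
constants independent of $n$. Fix $c>0$ so small that every curve of slope at
least $\ep n/4$ has genus at least $2cn^2$. An integral curve is \emph{big} if it
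has degree at most $n$ and genus at least $cn^2$. On a big curve, a bounded
number of jet conditions on holomorphic forms are independent, and $O(n)$ such
conditions are independent up to an error $O(1)$ (Fact \ref{cast}).

\begin{lem}\label{covers}
Let $F$ be a family of big curves with defect $O(n)$.

{\rm(a)} There is a largest cover $T=T(F)\to S$ to which its general members
lift. It lies in a bounded family. The map from the normalized universal curve
to $T$ has irreducible general fiber, even after a finite base change.

{\rm(b)} If $F$ is full, then $T$ is birational to a K3 surface of Picard rank
one, and $T\to S$ is \'etale along the general curve. Moreover, the map
$(C,a,b)\mapsto(a,b)\in T\times T$ on two-pointed curves has irreducible general
fiber.
\end{lem}

\begin{proof}
(a) Consider any such cover, and work on its minimal resolution. The tangent
forms of $F$ vanish on the ramification divisor $K_T$, so Clifford's theorem
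gives $K_T\cdot C=O(n)$. Thus $C^2\ge cn^2$. Since $H\cdot C=O(n)$, the Hodge
index theorem bounds the degree of $T$. So a largest cover exists, and it is the
Stein factorization after any further base change.

Put $\beta=K_T\cdot H$. Every $(-1)$-curve has positive degree, so the surface
is obtained from its minimal model by at most $\beta$ blowups. Hence
$K_T^2\ge-\beta$. The Cauchy--Schwarz inequality in the negative definite space
$C^\perp$ gives $\beta=O(1+\sqrt\beta)$. The branch curve therefore has bounded
degree, and $T$ lies in a bounded family.

(b) Since $\omega_{\wt C}$ is globally generated, $K_T\cdot C=0$. Restriction to
$C$ gives $h^0(12K_T)=1$, so $T$ has Kodaira dimension zero by Enriques'
criterion. Its transcendental lattice has rank at least $21$, so its minimal
model is a K3 surface of Picard rank one.

Let $T'$ be the largest cover for the curves through a very general point
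$a\in T$. Here the ramification divisor restricts to $0$ or $a$ on $\wt C$, and
$h^0(\wt C,12a)=1$. So $T'$ is again birational to a K3 surface. Each connected
component of its ramification divisor then maps onto a union of rational curves,
which misses $a$. Thus $T'\to S$ is \'etale along the curves, all nearby curves
lift, and $T'=T$. This proves the last assertion.
\end{proof}

In case (b) we identify $T$ with its K3 model and write $H_T$ for its
polarization. We also write $T(C)$ for the cover attached to the Severi component
of $C$.

\subsection{Necks and ends}
Let $B$ be a normal family of integral curves. For $w\in B$, let $C_w$ be the
corresponding divisor and $\wh C_w$ the fiber of the normalized universal curve.
The points of $\wh C_w$ over $x\in S$ correspond to the irreducible factors of
the equation of the universal curve at $(w,x)$. Two branches through the same
point of $\wh C_w$ are said to be \emph{glued}.

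A \emph{neck} is an ordinary node of $C_w$ whose branches are glued. The family
has local equation $xy=t$ there, with $t\not\equiv0$. It is a \emph{self-neck} if
both branches lie on one component. More generally, suppose that a simple
component $C'$ meets the support of the rest of the curve transversally, at a
point where both are smooth. We call this point an \emph{end} of $C'$ if the
branch of $C'$ is glued to another branch, and \emph{free} otherwise. A neck or
an end has a \emph{loop}, namely a small circle on the branch in question,
transported to nearby curves. It is \emph{essential} if the loop is nonzero in
the homology of the nearby normalizations.

For a big Severi component $V$, we take as base the normalization $\wh V$ of $V$
in the Galois cover which orders the nodes and their branches. Smoothing some
nodes of a Severi component $V'$ gives a Severi component $V\supset V'$ and a
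finite map $\wh V'\to\wh V$. We then say that $V'$ is obtained from $V$ by
\emph{pinching} these \emph{new} nodes.

Two nodes are \emph{exchangeable} if their transposition lies in the monodromy
group of the set of nodes. This is an equivalence relation, and it survives the
smoothing of other nodes. Smoothing either of two exchangeable nodes gives the
same Severi component.

\section{Purity}

\begin{lem}\label{flux}
Consider a neck $xy=t$ at $w$. At points near $w$ with $t\ne0$, its loop does not
separate the normalization of the component on which it lies.
\end{lem}

\begin{proof}
Suppose that it does, along a sequence tending to $w$. Cap one of the two halves
with the disc $y=t\bar x/|t|$, $|x|^2\le|t|$. A subsequence of the resulting
$2$-cycles converges to a cycle supported on $C_w$. Their classes are therefore
eventually algebraic, and $\sigma$ has integral zero on them. But $\sigma$
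vanishes on the holomorphic part, and its integral on the disc is asymptotic to a
nonzero multiple of $t$.
\end{proof}

We say that a homology class \emph{vanishes} at a point of the base if it lies in
the span of the vanishing cycles of some stable limit over that point. The loci
below are considered near $w$.

\begin{prop}\label{purity}
{\rm(a)} Let $B$ be a family of integral curves, and suppose that $C_w$ has a
simple component. Let $\Sigma\ni w$ be a component of the locus of nonintegral
curves, and let $\nu$ be the number of self-necks of its general member. Then
\[ \codim\Sigma\le\gamma(B)-\gamma(\Sigma)-\nu+1. \]

{\rm(b)} Let $e$ be a neck at $w\in\wh V$ joining two different components. Every
component $\Sigma\ni w$ of the locus where $e$ joins two different components is
full and has no self-necks. In particular, $\gamma(\Sigma)-\gamma(C_w)$ is at
least the number of self-necks at $w$.

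{\rm(c)} Let $\lambda\ne0$ be a combination of loops of ends at $w\in\wh V$.
Every component of the locus where $\lambda$ vanishes is full.

{\rm(d)} In a maximal proper full subfamily of $\wh V$, a big simple component
has at most two essential ends.
\end{prop}

\begin{proof}
Let $o$ be a general point of the locus $\Sigma$ in question, and let $g$ be the
genus of the general curve. Choose a general irreducible slice $(U,o)$ of
dimension $\codim\Sigma$ which meets $\Sigma$ only at $o$. Let $U^\circ$ be a
dense Zariski open subset over which the normalizations, with the marked points
used below, form a smooth family.

On each component $C_i$ of $C_o$, choose $g(C_i)$ disjoint circles which avoid
the singular points of the support and are independent in $H_1(\wt C_i)$. Their
preimages under a local retraction give $\gamma(\Sigma)$ monodromy invariant
classes on the nearby curves. Let $\alpha$ consist of these classes and of some
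loops to be specified, for a total of $s$ independent, mutually orthogonal
classes.

\emph{Two functions on $U^\circ$.} For type I, choose two distinct components of
$C_o$ and a small disc transverse to each at a general point. The discs cut out
divisors on the nearby curves. Scale each to have degree one, and let $P$ be
their difference. Define $P'$ in the same way, using two nearby discs. By the
Riemann bilinear relations, there is a unique differential $\eta$ of the third
kind with residue divisor $P$, zero periods on $\alpha$, and imaginary periods on
$\alpha^\perp$. Let $u$ be the real part of its integral over a chain which has
boundary $P'$ and intersection zero with $\alpha$.

For type II, let $\lambda$ be a combination of loops independent of $\alpha$.
Let $\eta$ be the holomorphic form with zero periods on $\alpha$, period $2\pi i$
on $\lambda$, and imaginary periods on $(\alpha,\lambda)^\perp$. Let $u$ be the
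real part of its period on a cycle in $\alpha^\perp$ which has intersection one
with $\lambda$. In both cases $u$ is single valued.

Fixing all the imaginary periods locally defines a \emph{leaf}. One half of these
periods determines $\eta$ holomorphically, and the other half imposes holomorphic
equations. So leaves are analytic subsets of codimension at most $h$, where
$h=g-s$ in type I and $h=g-s-1$ in type II. On each leaf, $u$ is the real part of
a holomorphic function.

\emph{Growth of $u$.} Pass to a proper model of $U$ carrying pointed stable
curves. Near any of its points, the $B$-periods and chain integrals of the
$A$-normalized differentials are linear in the logarithms of the node parameters,
up to bounded terms \cite[Chapter III]{Fa}. The function $u$ is a Schur
complement in the matrix of their real parts, after deleting the rows and columns
dual to $\alpha$. Its leading term is thus the solution of the corresponding
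electrical problem on the dual graph of the limit, cut along the loops in
$\alpha$; compare \cite{HJ,GKN}. The classes coming from the circles do not
affect this problem, because they have dual cycles which cross no node.

In type II, it follows that $u$ is locally bounded exactly where $\lambda$ is not
in the span of $\alpha$ and the vanishing cycles. In type I, the leading term is
the graph pairing of $P$ and $P'$. It can be computed using general discs, since
the difference of the divisors cut by two parallel discs is the divisor of a
local function. Hence $u$ is locally bounded if all the marked points lie on one
component of the cut curve. Otherwise the pairing is a positive energy, and $u$
is unbounded along an arc.

\emph{The maximum principle.} Suppose that $u$ is unbounded near $o$ and locally
bounded elsewhere. We claim that
\begin{equation}\label{hbound}
\dim U\le h+1.
\end{equation}
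Embed $U$ in a ball with coordinates $z$, and let $f\not\equiv0$ be a holomorphic
function vanishing on $U\setminus U^\circ$. For large $M$, the set
$\{|u|\ge M\}$ is nonempty and stays away from the boundary of the ball. So
$|z|^2+\log|f|$ attains a maximum on it, at a point of $U^\circ$. Through this
point passes an analytic set of dimension at least $\dim U-h-1$ on which $u$ is
constant. A strictly plurisubharmonic function has a maximum on that set, so the
set has dimension zero. This proves \eqref{hbound}.

For (a), use type I and put the loops of the self-necks in $\alpha$. For (b), add
the loop of $e$ and place the discs on its two sides. By Lemma \ref{flux}, the
classes remain independent and $u$ is locally bounded off $o$. We obtain
$\codim\Sigma\le g-\gamma(\Sigma)-\nu$. Since $\dim\Sigma\le\gamma(\Sigma)$, the
family $\Sigma$ is full and $\nu=0$. For (c), use type II with no additional
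loops.

In (d), three essential ends would give two independent loops $\lambda,\lambda'$.
By (c), the locus where some $\lambda+a\lambda'$ vanishes has full components. By
maximality, $\Sigma$ is one of them. Type II with $\lambda'\in\alpha$ then gives
$\codim\Sigma\le g-\gamma(\Sigma)-1$, which is impossible.
\end{proof}

\begin{cor}\label{spread}
Let $B$ be a family of integral curves of degree at most $n$. Let $M$ be a simple
component of $C_w$ with $\nu$ self-necks. Then $w$ lies in a subfamily of
dimension at least
\[ g(M)+\nu-\df B-n \]
along which the divisor $C_w-M$ is fixed.
\end{cor}

\begin{proof}
Apply Proposition \ref{purity}(a) repeatedly to the component whose limit
contains $M$, until its limit is $M$. This takes fewer than $n$ steps. Consider
the defect plus the number of the given necks that have become nodes. Each step
raises this sum by at most one. Finally, fix the other components, at a cost of
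at most the sum of their genera.
\end{proof}

\section{Exchanging nodes}

Throughout this section, $V$ is a big Severi component of genus $g$.

\subsection{Divisors of reducible curves}
A divisor of $\wh V$ can constrain a big component only at the points where it is
glued to the rest of the curve.

\begin{lem}\label{local}
Let $\Delta\subset\wh V$ be a divisor with general member $C_1+Y$, where $Y\ne0$
and $C_1$ is a big simple component. Let $\bar C_1$ be the normalization of $C_1$
away from its necks. Through a general point of $\Delta$ there is a subfamily
with the following properties. The divisor $Y$ is fixed along it, and at its
general point its tangent forms include $H^0(\omega_{\bar C_1}(-G))$. Here $G$ is
effective, of degree at most one, and supported at points glued to $Y$.

The same holds if $C_1$ is the union of a big simple component and a simple
component of positive genus, joined by necks.

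For irreducible $C_1$, if we allow $\deg G\le2$, we can also keep fixed the
limiting branch value of one ramification point, converging to $Y$, of a local
projection.
\end{lem}

\begin{proof}
After a finite base change, there is a family of stable maps near the general
point of $\Delta$. On a nearby curve choose the following points.
\begin{enumerate}
\item For each component $Y_i$ of $Y$, take $g(Y_i)$ points converging to very
general points of a component of the domain which covers $Y_i$.
\item Take one more point converging to a very general point over $Y$, and the
given ramification point if there is one.
\end{enumerate}
Require the curve to pass through the images of these points or, for the
ramification point, to keep the branch value. For general choices, the tangent
space of the resulting locus consists of the forms vanishing at all these points.

Let $W$ be a component of the limit of these loci through the chosen point of
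$\Delta$. The conditions in (1) fix $Y$ along $\Delta$, and passing through one
more general point of $Y$ then cuts out $\Delta$ locally. So $W\subset\Delta$,
and $Y$ and the branch value are constant on $W$. At a very general point of $W$,
its tangent space is the limit of the tangent spaces above along a suitable arc.

Take a regular semistable model over that arc. Regard the points in (2) as chips
on the dual graph, with $\bar C_1$ and the chains over its necks as the sink.
Fire sets of vertices outside the sink for as long as no vertex goes into debt.
This twists the line bundle of all the marked points by an effective vertical
divisor, to a bundle $\sh L$ with $\sh L|_{\bar C_1}=\sh O(G)$ and $G$ as stated.

When the process stops, every nonempty set of vertices outside the sink contains
a vertex with fewer chips than edges leaving the set; this is Dhar's criterion
\cite{Dh}. On the corresponding component, a divisor of negative degree does not
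become effective on adding the general points of (1). Consequently a section of
$\sh L$ on the central fiber which vanishes on the sink is zero. So
$h^0(\sh L_0)=h^0(\bar C_1,G)=1$. By duality and base change, every section of
$\omega\otimes\sh L^{-1}$ on the central fiber extends. These sections include
$H^0(\omega_{\bar C_1}(-G))$, extended by zero.
\end{proof}

\begin{cor}\label{pinch}
Suppose that a neck $xy=t$ has one branch on a big component and the other on a
component of positive genus. Then every component of $\{t=0\}$ is full. Its
general member is either integral or has exactly two components, which meet at
the neck.
\end{cor}

\begin{proof}
The neck is essential by Lemma \ref{flux}, so $\gamma\le g-1$ and the divisor is
full. Let $C_1$ be the union of the components through the neck. If there were
another component, Lemma \ref{local} would give a tangent form with nonzero
residue at the neck. Such a tangent vector smooths the neck to first order, a
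contradiction.
\end{proof}

\subsection{Collisions}

\begin{prop}\label{exchange}
Let $u\ne v$ be points of $\wh C_w$ over the same point of $S$. Suppose that all
branches at $u$ belong to one big simple component. Then the nodes whose two
branches converge to $u$ and $v$ are pairwise exchangeable.
\end{prop}

\begin{proof}
Let $\sh U_u$ and $\sh U_v$ be the germs of the normalized universal curve. The
central fiber of $\sh U_u$ has no multiple branches, so monodromy fixes the
boundary circles of its general fiber. That fiber is therefore connected, and
$\sh U_u\times_{\wh V}\sh U_v$ is an irreducible germ of dimension $g+2$. The
locus where the two points have the same image in $S$ is defined by two equations
and is finite over $\wh V$. Its components are the nodes in the statement. By
Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA}, it is connected in
codimension one. So it suffices to treat two nodes which converge to the same
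pair $(u',v')$ at the general point of a divisor $\Delta$.

Suppose that the general member of $\Delta$ is not integral. By Lemma \ref{local}
and Fact \ref{cast}, we can move any branch at $u'$ to first order while keeping
the other branches through that point fixed. The singularity is constant along
$\Delta$. Hence $u'$ and $v'$ each lie over a single smooth branch, and these two
branches are transverse. The second is multiple, since two nodes converge there.

Project the nearby curves onto this multiple branch. If no ramification point
converged to $v'$, the sheets would be discs. They would be distinguished by
their nodes with the branch at $u'$, and the universal curve over $\wh V$ would
be reducible at $v'$. So a ramification point converges to $v'$ all along
$\Delta$. But the last part of Lemma \ref{local} moves the branch at $u'$ while
keeping that limit fixed, a contradiction.

Thus the general member of $\Delta$ is integral. It is not nodal, so it has genus
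$g$ and $\df\Delta=1$. By Fact \ref{cast}, its only singularity other than nodes
is one ordinary tacnode, whose two branches move independently. The monodromy
around this divisor is the required transposition.
\end{proof}

\begin{lem}\label{fewnecks}
Let $\Sigma\subset\wh V$ be a full family in which a neck joins a big component
$C'$ to another component $Q'$ of genus at least two. Then the image of $\Sigma$
in $V$ lies in the image of a family of the same kind, which is a component of a
locus as in Proposition \ref{purity}(b), and in which one of the following holds:
\begin{enumerate}
\item the lift of $C'$ to $T=T(C')$ is smooth;
\item at most $\deg(T/S)+1$ necks join $C'$ to $Q'$.
\end{enumerate}
\end{lem}

\begin{proof}
Enlarge $\Sigma$ so that its dimension is maximal. Then it is such a component
and has no self-necks. Suppose that (1) and (2) both fail. There are then at
least three necks, and two of them, $a$ and $b$, lie on the same component $Q_T$
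of the preimage of $Q'$ in $T$.

Fix all components other than $C'$. Since $g(Q')\ge2$, a general point of
$Q_T\times Q_T$ is general in $T\times T$. By Lemma \ref{covers}(b), exactly one
component of the space of triples $(C',a,b)$ over $Q_T\times Q_T$ dominates
$Q_T\times Q_T$. By Fact \ref{cast}, we can put a node $\xi$ of the lift of $C'$
at a general point of $Q_T$, and its two branches move independently. So $\Sigma$
contains a point at which $a$ and $b$ are the two branches of $\xi$.

Pinch $b$. As there are at least three necks, Corollary \ref{pinch} gives a
family of integral curves. By Proposition \ref{exchange} at the point just found,
the new node is exchangeable with $\xi$. Smoothing $\xi$ therefore returns us to
$V$. We obtain a point of $\wh V$, over the general curve of $\Sigma$, which has
the neck $a$ and a self-neck. Proposition \ref{purity}(b) now contradicts
maximality.
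\end{proof}

\section{A minimal counterexample}\label{minimal}

Let $K$ be a constant depending only on $\ep$ and $H^2$, to be determined in
Lemma \ref{neck}. Fix integers $m>y_0>2(K+1)/\ep$, with $m$ so large that smooth
curves in the $m$th multiple of a K3 polarization of Picard rank one have
gonality at least $4$.

\begin{defn}
A Severi component $V$ is \emph{split} if, on the K3 surface $T=T(V)$, it is
obtained from a nodal curve $Q+C''$ by smoothing some of the points of
$Q\cap C''$. Here $Q$ is general in $|mH_T|$, and $C''$ is general in a primitive
Severi component of $T$. We also call the general member of $V$ split.
\end{defn}

A big curve which is smooth on its cover moves there in a complete linear system,
so it is split. Theorem \ref{main} will follow easily from the next statement.

\begin{thm}\label{split}
For large $n_0$, every Severi component of degree $n_0$ and genus at least
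$\ep n_0^2$ is split.
\end{thm}

Assume that this fails. Let $n\le n_0$ be minimal such that some Severi component
$X$ of degree $n$ and slope $s_X\ge\ep(n_0+n)/2$ is not split. Then $n$ is large
with $n_0$, and $s_X\ge\ep n$. Write $g$ for the genus of $X$. By minimality,
\begin{equation}\label{ind}
\text{Severi components of degree $d<n$ and slope at least
$s_X-\tfrac\ep2(n-d)$ are split.}
\end{equation}
We show in this section that being split passes from a component of a limit curve
to the ambient family.

\begin{lem}\label{splitoff}
Let $\Sigma\subset\wh V$ be a full family. Suppose that it has a big simple
component $C'$ which splits as $Q+C''$, with $C''$ big, and which has no
self-necks and at most two essential ends. Then $V$ contains a full family of
nodal curves with two components $Q^+$ and $C^+$, which specialize to curves
containing $Q$ and $C''$ respectively. If $C'$ has at most two ends altogether,
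then $Q^+=Q$, and its necks are those of $Q+C''$.
\end{lem}

\begin{proof}
Fix the rest $Y$ of the curve, and specialize $C'$ to $Q+C''$. We can arrange for
two given ends to specialize to $C''$. Indeed, suppose that one lands on $Q$, on
a component $Y_T$ of the preimage of $Y$ in $T(C')$. Since $Q$ is very ample, we
can move it until this end and a neck of $Q+C''$ both reach a chosen point of
$C''\cap Y_T$. The monodromy there, inside the Severi component of $C'$,
exchanges the end with the chosen point.

So we may assume that all ends on $Q$ are inessential. The loops of the necks of
$Q+C''$ then have sum zero. Pinch these necks one at a time, using Corollary
\ref{pinch}. By Lemma \ref{flux}, the curve acquires two components no later than
the next to last step. Both have gonality at least $4$, so the curve is nodal. If
there are no ends on $Q$, its component is a deformation of $Q$ alone.
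\end{proof}

\begin{prop}\label{transfer}
Let $V$ be a Severi component of degree $d\le n$. Suppose that it has a full
subfamily $\Sigma$ with a big split component, such that
\[ g(V)-\gamma(\Sigma)\le Kn\quad\text{and}\quad\gamma(\Sigma)\ge(s_X-K)d. \]
Then $V$ is split.
\end{prop}

\begin{proof}
We use induction on $d+g(V)$, and may assume that $\Sigma\ne V$. Let $\Sigma_1$
be a maximal proper full subfamily containing $\Sigma$, and let $C'$ be its
component of largest slope. That slope is at least $s_X-K$, so $C'$ is big and
simple.

We claim that $C'$ is split. If $\deg C'\le n-y_0$, this is \eqref{ind}.
Otherwise the other components have bounded degree. The limits of $C'$ along
$\Sigma$ then contain the given split component, and they form a full family
satisfying the two inequalities inside the Severi component of $C'$. So the
inductive hypothesis applies.

It follows that $V$ contains a full family of nodal curves with two components,
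one of them big and both of degree at least $m$. This is clear if $\Sigma_1$
consists of integral curves. Otherwise $C'$ has no self-necks, by maximality and
Corollary \ref{pinch}, and we apply Proposition \ref{purity}(d) and Lemma
\ref{splitoff}.

Apply Lemma \ref{fewnecks} to this family. In case (1), a big component is split.
In case (2), we have $\gamma\ge g(V)-O(1)$. The component of larger slope then
has slope at least $s_X-K-1$ and degree at most $n-m$, so it is split by
\eqref{ind}. In either case, call the split component $C$ and put $T=T(C)$.

Pinch all but two of the necks, obtaining $V'\subset V$. Suppose first that the
lift of $C$ to $T$ extends to the other component, compatibly with all the necks.
Then $V$ lifts to $T$, because $T\to S$ is \'etale along the curve. Lemma
\ref{splitoff} for $V'$, followed by Proposition \ref{purity}(b) for $V$, shows
that $V$ is split.

Otherwise we can choose the two remaining necks so that no lift is compatible
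with both. Lemma \ref{splitoff} gives a family $Q+C^+$ in $V'$ in which $C^+$
does not lift compatibly to $T$. Since a limit of $C^+$ contains $C''$, the cover
$T(C^+)$ is a proper subcover of $T$. We then repeat the argument from the
application of Lemma \ref{fewnecks}, with the family $Q+C^+$. The degree of the
cover drops each time, so the process ends.
\end{proof}

\begin{cor}\label{star}
{\rm(a)} In a full subfamily of $X$ with $\gamma\ge g-Kn$, no big component is
split, and some component has degree greater than $n-y_0$.

{\rm(b)} Every full subfamily of $X$ with $\gamma\ge g-\sqrt n$ consists of
integral curves.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{transfer}. For the others,
apply \eqref{ind} to the component of largest slope.
\end{proof}

\section{Trading ends on a multiple curve}

We now extend the exchange in Lemma \ref{fewnecks} to ends on a multiple
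component, in families which need not be full. Let $Z\subset\wh X$ have general
member $C'+Y$, where $Y$ is fixed and $C'$ is big and simple. Let $D$ be a smooth
component of $Y$ whose degree and multiplicity $\mu$ are bounded. Assume that the
family of the curves $C'$ has defect $\delta=O(n)$, and that $C'$ has $O(n)$
self-necks.

\begin{defn}
The family $Z$ is \emph{stable along $D$} if the following hold.
\begin{enumerate}
\item The curve $C'$ stays integral and simple outside codimension
$\sqrt n/2$.
\item No subfamily of codimension $j\in\{0,1\}$ has a moving point of $C'\cap D$
of multiplicity at least $j+2$.
\end{enumerate}
\end{defn}

\subsection{Freeing ends}
Consider Severi components $V$ obtained from $X$ by pinching boundedly many
nodes, together with a lift of $Z$ to $\wh V$. Let $\sh G\to Z\times D$ be the
normalized family of those components of $\wh C_z$ which lie over $D$. Its degree
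is at most $\mu$, and pinching cannot decrease it. We may therefore choose $V$ so
that pinching up to $11\mu$ further nodes leaves $\sh G$ unchanged. Call an end
of $C'$ on $D$ \emph{sparse} if it lies on a component of $\sh G$ carrying at
most $20\mu$ ends. There are $O(1)$ sparse ends.

\begin{lem}\label{free}
An end $a$ which is not sparse can be made free by pinching at most $\mu$ nodes,
all on the branch of $C'$ at $a$. The other ends are unaffected. Every point of
$\sh G$ that was glued to $a$ maps to a point of the new fiber $\wh C_z$ which is
joined to $a$ by a new node. This can be repeated, as long as at most ten ends
are freed at any time.
\end{lem}

\begin{proof}
The local equation at $a$ deforms $xy^\mu$. By Weierstrass division, it has a
factor deforming $x$ on a locus defined by $\mu$ equations, and this locus
contains $Z$. The loop of $a$ is essential by Fact \ref{glue}(a), and it vanishes
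on this locus. By Proposition \ref{purity}(c) and Corollary \ref{star}(b), the
family $Z$ lies in a Severi component $V'$ of codimension at most $\mu$ in which
the loop is homologous to zero.

By Fact \ref{glue}(c), the gluing changes at no more than $\mu$ ends. So each
component of $\sh G$ that passed through $a$ still carries other ends. By Fact
\ref{glue}(a), the point $a$ is free in $V'$. Now smooth those new nodes which do
not lie on its branch. The remaining assertions follow from Fact \ref{glue}(c).
\end{proof}

\subsection{The trade}

\begin{prop}\label{trade}
Suppose that $Z$ is stable along $D$, and that $C'$ has more than $\delta+O(1)$
moving ends on $D$, for a suitable constant. Then one of the following holds.
\begin{enumerate}
\item The same family of curves has a lift to $\wh X$ in which $C'$ has one more
self-neck and has lost at most one end.
\item There is a subfamily of codimension $O(n)$ whose curves $C'$ lift to a
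cover $T$ as in Lemma \ref{covers}(a), and form there a subvariety of codimension
$O(n)$ in a linear system.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $V$ as above and fix the sparse ends in general position. Let $Z_0$ be the
resulting family, and put $T=T(Z_0)$. It still satisfies the second stability
condition, and the first in codimension two. By Fact \ref{moving}, the number of
its moving ends exceeds any prescribed constant. Call a singular point of the
lift of $C'$ to $T$ \emph{good} if it is an ordinary node of $C'$, is not a
self-neck in $\wh X$, and sweeps out $T$.

\emph{Case 1: there is no good point.} Each singular point other than a self-neck
imposes a condition on the tangent forms. By Fact \ref{cast}, there are $O(n)$
singular points. Fix them, and then fix the infinitely near singular points one
at a time. Each of the latter costs at most one dimension, and forces the tangent
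forms to vanish at two or more further points. By Fact \ref{cast} again, this
ends after $O(n)$ steps. The curves are now smooth on a fixed blowup of the
resolution of $T$. Fixing their linear equivalence class costs $O(1)$ dimensions.
The canonical class of the blowup is effective, so their complete linear system
has dimension at most $g(C')$. This gives (2).

\emph{Case 2: there is a good point $\xi$.} After a finite base change, the
moving points $b$ of $C'\cap D$ and the points $q$ of $\sh G$ above them are
sections. Call such a pair $(b,q)$ a \emph{vertex}. It is \emph{glued} if $b$ and
$q$ have the same image in $\wh C_z$. If $b$ is free, the vertex determines a
nonempty set of nodes, which are pairwise exchangeable by Proposition
\ref{exchange}.

Choose a very general $x\in D$, a point $t\in T$ over $x$, and a component $Z_1$
of the fiber of $\sh G$ over $x$. There are $O(1)$ choices of $(t,Z_1)$, and
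every moving end passes through $x$. So we can choose $(t,Z_1)$ such that two
glued vertices, on different ends, each specialize along a divisor of $Z_1$ to a
point over $t$ paired with the tautological point of $\sh G$.

Cut $Z_1$ by general hyperplanes down to a surface $Z_2$. By stability, every
curve $C'$ in $Z_2$ is integral and meets $D$ at $x$ with multiplicity at most
two. By Lemma \ref{covers}(a) and Bertini's theorem, the map to $T$ from the
normalized family of the curves $C'$, restricted to $Z_2$, has irreducible
general fiber. Its fiber over $t$ is therefore a connected curve.

Form the graph $\Gamma$ of those vertices which specialize, somewhere on $Z_2$,
to a point of this curve paired with the tautological point of $\sh G$. Join two
vertices when they have a common such specialization. Then $\Gamma$ is connected,
and it contains glued vertices on two different ends. The good point $\xi$ passes
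through $t$ at some $z_0\in Z_2$. Its two branches give vertices $v$ and $v'$ of
$\Gamma$, on points $b$ and $b'$.

\emph{Claim.} Suppose that at most six ends have been freed. Consider a path in
$\Gamma$ consisting of unglued vertices, whose first and last vertices lie on
free points. Then the nodes of these two vertices are exchangeable.

To cross an edge, temporarily free the at most two points of $C'\cap D$ which
converge to $x$. By Fact \ref{glue}(b), the curve $C'$ is then unglued from $Y$
over $x$ in the limit. So Proposition \ref{exchange} exchanges the nodes of the
two vertices. Since the vertices were unglued, none of these nodes is new, and
the transpositions survive the smoothing of the temporary nodes. Keep the point
of the second vertex free while passing to the next edge, so that the same set of
nodes is used twice. This proves the claim.

Starting from $v$, grow a connected subgraph of $\Gamma$ one vertex at a time,
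until it contains glued vertices on two different ends. Do the same from $v'$.
Free these ends, and also $b$ and $b'$, obtaining a Severi component $V''$. By
the claim and Lemma \ref{free}, the nodes of $v$ are exchangeable with at least
two new nodes, and so are those of $v'$. Choose nodes $\nu$ of $v$ and $\nu'$ of
$v'$, and distinct new nodes $\theta$ and $\theta'$ exchangeable with $\nu$ and
$\nu'$ respectively.

Smooth $\nu$. At $z_0$, the branch $b$ is now glued to a sheet over $D$, while
$b'$ is free. By Proposition \ref{exchange}, the nodes $\xi$ and $\nu'$ become
exchangeable. If $\xi$ is already exchangeable in $V''$ with $\theta$ or
$\theta'$, call that node $\theta'$. Otherwise, conjugate by a monodromy element
of $V''$ which fixes $\xi$ and takes $(\nu,\nu')$ to $(\theta,\theta')$. In both
cases, $\xi$ and $\theta'$ are exchangeable once the other new nodes have been
smoothed.

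So we return to $X$ if we smooth $\xi$ together with all the nodes which are new
relative to $X$, except for $\theta'$. In the resulting lift, $\xi$ is a
self-neck. By Fact \ref{glue}(c), only the end carrying $\theta'$ can have been
lost. Since $Z_0$ contains a general point of $Z$, this gives (1).
\end{proof}

\section{Proof of the main theorem}\label{proof}

We keep the minimal counterexample $X$ of \S\ref{minimal}. In \S\ref{force} we
take a component of maximal slope and force it to split off a curve $D$. This
creates so many ends on $D$ that trading all of them would increase the slope. So
the second alternative of Proposition \ref{trade} must occur, and we get a family
of small codimension in a linear system. In \S\ref{reduced} we use that family to
split off a curve with multiplicity one. In \S\ref{finish} we show that this
contradicts Corollary \ref{star}, and we deduce the Main Theorem.

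The constants $C_0,K_0,K_1,K'$ and $K$ below do not depend on $m$ or $y_0$, so the
choices made in \S\ref{minimal} are not circular.

\subsection{Forcing a component}\label{force}
Let $\rho\ge\ep n$ be the largest slope of a simple component of a curve in $X$.
By Corollary \ref{spread}, a simple component $C'$ with $\nu$ self-necks at a
point of $\wh X$ satisfies
\begin{equation}\label{slope}
g(C')+\nu\le\rho\deg C'+n.
\end{equation}
Call a family $F\subset\wh X$ \emph{$K_0$-optimal} if its general member is
$C'+Y$, with $Y$ fixed and $C'$ big and simple, and if
$\dim F\ge\rho\deg C'-K_0n$. Corollary \ref{spread} also gives a $1$-optimal
family.

Let $F$ be $K_0$-optimal, and let $D\not\subset Y$ be an integral curve of
bounded degree $r$. Let $\Sigma$ be a component of the locus in $F$ of curves
containing $D$, and let $Z\subset\Sigma$ be a subfamily of codimension $j\le rn$.
Write the limit of $C'$ along $Z$ as $\sum C_i+Y'$. Here the $C_i$, the
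\emph{main components}, are those which are simple in the whole curve and have
slope at least $\rho/2$. Let $d_i$ and $g_i$ be their degrees and genera. Let
$\kappa_i$ be $C_i\cdot D$ minus the number of free points of $C_i$ on $D$.

\begin{lem}\label{count}
There is a constant $C_0$, depending only on $\ep$ and $H^2$, such that the
following hold.

{\rm(a)} There are at most $C_0$ main components, and $\deg Y'\le C_0(K_0+r)$.

{\rm(b)} $\sum_i(g_i+\kappa_i-\rho d_i)\ge(\ep r-K_0)n-j-O(1)$.

{\rm(c)} If $Z=\Sigma$, each $C_i$ moves, with the rest of the curve fixed, in a
family of defect at most $(K_0+1)n$.
\end{lem}

\begin{proof}
Main components are big, so their number is bounded. Containing $D$ imposes at
most $rnH^2+1$ conditions, so only $O(n)$ genus is lost along $Z$. In particular,
the moving multiple components have genus $O(n)$, and all moving components of
$Y'$ have slope less than $\rho/2$. As $g_i\le\rho d_i$, we get
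\[ \rho\deg C'-K_0n-rnH^2-1-j\le\dim Z\le\rho\deg C'-\tfrac\rho2\deg Y'. \]
This proves (a).

A free point on $D$ persists as a point of intersection with $D$ on all nearby
curves. By B\'ezout's theorem, near a general point of $Z$ a curve of $F$
contains $D$ as soon as it passes through $\sum\kappa_i+Y'\cdot D+1$ general
points of $D$. Hence
\[ \dim F-\textstyle\sum\kappa_i-j-O(1)\le\dim Z\le\sum g_i+O(1). \]
Since $\deg Y'\ge r$, this proves (b). Part (c) is Corollary \ref{spread},
applied to the family of the curves $C'$.
\end{proof}

\begin{lem}\label{linear}
For some constant $K_1$, there is a $K_1$-optimal family whose moving curves lift
to a cover $T$ as in Lemma \ref{covers}(a), and have codimension at most $K_1n$
in a linear system there.
\end{lem}

\begin{proof}
Take a $1$-optimal family and a general $D\in|rH|$, with $r$ a large constant.
Starting from $Z=\Sigma$, perform the following operations for as long as
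possible.
\begin{enumerate}
\item Pass to a subfamily of codimension less than $\sqrt n$ on which a main
component ceases to be integral.
\item Suppose that a subfamily of codimension $e\in\{0,1\}$ has a moving point of
$(\sum C_i)\cap D$ of multiplicity at least $e+2$. Pass to this subfamily and fix
that point.
\end{enumerate}
We claim that the process ends in codimension at most $K'n$, with
$\delta:=\sum g_i-\dim Z\le K'n$, where $K'$ does not depend on $r$.

As long as the codimension is at most $rn$, Lemma \ref{count}(a) shows that
operation (1) occurs $O(1)$ times and that $D$ has multiplicity at most $2C_0$.
Initially $\delta\le2C_0n$, by Lemma \ref{count}(c), and afterwards $\delta$
grows by at most the codimension plus $O(1)$. Let $f$ be the degree of the fixed
part of $(\sum C_i)\cap D$. By Fact \ref{moving}, we have $f\le\delta+O(1)$.
Operation (2) raises $f$ by at least $3/2$ times its codimension. Operation (1)
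lowers $f$ by $O(1)$, unless it increases the multiplicity of $D$. So between two
such increases, the codimension grows by at most $2\delta+O(\sqrt n)$, with
$\delta$ measured at the start. There are at most $2C_0$ increases, and the claim
follows once $r>K'$.

By Lemma \ref{count}(b), for large $r$ some main component satisfies
\[ g_i+\kappa_i-\rho d_i\ge(2K'+2)n. \]
Fix all the other components in general position. The resulting family is stable
along $D$, the curve $C_i$ moves with defect at most $K'n+O(1)$, and it has at
least $\kappa_i-K'n-O(1)$ moving ends on $D$. Since $\kappa_i=O(n)$, we have
$g_i\ge\rho d_i-O(n)$. So by \eqref{slope}, the curve $C_i$ has $O(n)$ self-necks
in any lift.

There are enough ends to apply Proposition \ref{trade} more than
$\rho d_i-g_i+n$ times. If its first alternative held every time, we would
contradict \eqref{slope}. So the second holds at some stage, and it gives the
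required family.
\end{proof}

\subsection{A reduced splitting}\label{reduced}

\begin{lem}\label{neck}
There is a constant $K$, depending only on $\ep$ and $H^2$, with the following
property. At some point of $\wh X$, a neck joins a big component to a component
$D$ with $g(D)\ge2$ and $D\cdot H<K$.
\end{lem}

\begin{proof}
Let $F$, $T$ and the linear system $\Lambda$ be given by Lemma \ref{linear}.
Since $T$ lies in a bounded family, its resolution has a very ample divisor $A$
of bounded degree. Take $Q$ general in $|kA|$, with $k$ a large constant, and let
$D$ be its image in $S$. Then $Q\to D$ is birational, and $r=\deg D\ge k$ is
bounded.

The system $\Lambda(-Q)$ has dimension at least $cn^2/2$ and does not depend on
$Q$. Let $Q_j$ be any component of the preimage of $D$. It is the general member
of a family covering $T$, and no curve of $\Lambda(-Q)$ contains more than $n/k$
general members of that family. So containing $Q_j$ imposes at least $ckn/4$
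conditions on $\Lambda(-Q)$. On the other hand, $F$ meets $Q+\Lambda(-Q)$ in
codimension at most $K_1n$. For large $k$, some curve of $F$ therefore contains
$D$ with multiplicity one.

Apply Lemma \ref{count} to a component $\Sigma$ through that curve. Some main
component has $\kappa_i\ge(\ep r-K_1)n/C_0-O(1)$. By Lemma \ref{count}(c) and
Fact \ref{moving}, the fixed or multiple points of $C_i\cap D$ contribute at most
$2(K_1+1)n+O(1)$ to $\kappa_i$. So for large $k$, the curve $C_i$ has an end on
$D$. Since $D$ is simple, this end is a neck.
\end{proof}

\subsection{The induction}\label{finish}

\begin{proof}[Proof of Theorem \ref{split}]
Near the point given by Lemma \ref{neck}, the curves containing $D$ have
codimension at most $Kn$ in $\wh X$. On this locus the neck joins two different
components. By Proposition \ref{purity}(b), there is a full family with
$\gamma\ge g-Kn$ in which a neck joins a big component $C'$ to a component $Q'$
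of genus at least two. Enlarge it to a family $\Sigma$ as in Lemma
\ref{fewnecks}.

By Corollary \ref{star}(a), the rest of the curve has bounded degree and $C'$ is
not split. So only $O(1)$ necks join $C'$ to $Q'$, and the other points of
$C'\cap Q'$ are free. As in Lemma \ref{count}(b), it follows that near a general
point of $\Sigma$, containing $Q'$ imposes $O(1)$ conditions on $\wh X$. The
curves containing $Q'$ lie in the locus of Proposition \ref{purity}(b), of which
$\Sigma$ is a component. Thus $\gamma(\Sigma)=\dim\Sigma\ge g-O(1)$. This
contradicts Corollary \ref{star}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertion about components which are not primitive is Lemma \ref{covers}(b).
For the rest, apply Theorem \ref{split} with $\ep/2$ in place of $\ep$. By Lemma
\ref{fewnecks}, a primitive component of $V_g(nH)$ is obtained by smoothing $k$
points of $Q\cap C''$ on a nodal curve $Q+C''$. Here $Q$ is general in $|mH|$,
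the curve $C''$ is general in a primitive Severi component of degree $n-m$, and
either $k=2$ or $C''$ is smooth. The integers $k$ and $g(C'')$ are thus
determined by $n$ and $g$.

Conversely, given such a curve, the nodes which are kept impose independent
conditions on $|nH|$, because the partial normalization at these nodes is
connected. So they define a single smooth branch of the Severi variety. The
corresponding component is primitive, since that of $C''$ is. It does not depend
on the choice of the $k$ points, by the uniform position theorem applied to
$Q\cap C''$.

If $C''$ is smooth, existence and uniqueness follow. Otherwise they follow from
the same statements in degree $n-m$ and genus $g-g(Q)-1$. Repeating this
reduction lowers the genus by $O(n)$ in total. So the genus stays above
$\ep n^2/2$, the degree stays large, and Theorem \ref{split} applies at every
step. Eventually $C''$ is smooth, which completes the proof.
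\end{proof}

\section{Appendix}

We collect the elementary facts used above.

\begin{fact}\label{cast}
The normalization of a big curve has gonality at least a positive constant times
$n$. An effective divisor $A$ of degree $O(n)$ on it has $h^0(A)=O(1)$.
Consequently, the map $H^0(\omega)\to H^0(\omega|_A)$ has cokernel of dimension
$O(1)$, and it is surjective if $\deg A=O(1)$.
\end{fact}

\begin{proof}
For the gonality, apply the Castelnuovo--Severi inequality with a general pencil
in $|3H|$. The series $|A+3H|$ is birational of degree $O(n)$ on a curve of genus
at least $cn^2$, so Castelnuovo's bound gives $h^0(A+3H)=O(1)$. The last
assertion follows from Riemann--Roch.
\end{proof}

\begin{fact}\label{moving}
Let $F$ be a family of big curves $C$, and let $D$ be a fixed integral curve of
bounded degree. Then $C\cap D$ has at least $C\cdot D-\df F-O(1)$ distinct moving
points.
\end{fact}

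\begin{proof}
Near a general point of $F$, each branch of $C$ keeps its order of contact with
$D$. The restriction of a tangent form to the pullback of $D$ is therefore
determined by the velocities of the moving points along $D$. Now apply Fact
\ref{cast}.
\end{proof}

\begin{fact}\label{glue}
(a) The loop of an end is essential if and only if it does not disconnect
$\wh C_w$.

(b) Suppose that along a subvariety through $w$ the curve is a sum of two
divisors, which have no common component at $w$ and are generically unglued near
a point $x$. Then they are unglued over $x$ at $w$.

(c) Let $V'$ be obtained from $V$ by pinching nodes, let $w'\in\wh V'$ map to
$w\in\wh V$, and fix a general arc tending to $w'$. An end at $w$ can be free at
$w'$ only if a new node converges to it. Suppose moreover that
$\wh C_{w'}\to\wh C_w$ is bijective over a punctured neighborhood of $x$. Then
two points over $x$ have the same image exactly when they are linked by a chain
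of new nodes converging to $x$.
\end{fact}

\begin{proof}
(a) If the loop separates the general fiber, the two sides are invariant under
monodromy. Away from the loop, their closures in the normalized universal curve
are disjoint, by normality. So the loop separates $\wh C_w$. The converse is
clear.

For (b) and (c), write the universal curve near $x$ as the zero locus of a
Weierstrass polynomial. A partition of the branches of $\wh C_w$ into two groups
factors this polynomial over an annulus. The groups are unglued exactly when the
negative Laurent coefficients of the factors vanish. These coefficients are
holomorphic functions on the irreducible germ of the base at $w$, so it suffices
that they vanish on an open subset. In (b), they vanish near a general point of
the subvariety. In (c), they vanish near a general point of the arc if no new
node joins the two groups.
\end{proof}

\end{document}
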